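\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\hol}{hol}

\begin{document}

\title[Optimal Nilpotency Step and Positive Ricci Curvature]{Fundamental Groups of Optimal Nilpotency Step and Positive Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Kapovitch and Wilking, the fundamental group of a closed $n$-manifold with positive Ricci curvature has a subgroup of index at most $C(n)$ which is nilpotent of step at most $n-2$. Bru\`e, Naber and Semola showed that for $n\ge 9$ the step cannot be lowered to one.

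We prove that for $n\ge 7$ it cannot be lowered at all. For every prime $p\ge n-2$ we construct a closed $n$-manifold with $\Ric\ge n-1$ whose fundamental group is a $p$-group of step $n-2$.
\end{abstract}

\maketitle

\section{Introduction}

Generators $b_1,\dots,b_d$ of a group are called a \emph{nilpotent basis} if $[b_i,b_j]\in\langle b_1,\dots,b_{i-1}\rangle$ for $i<j$. Kapovitch and Wilking \cite{KW} proved that the fundamental group of a closed $n$-manifold with $\Ric>0$ has a subgroup of index at most $C(n)$ with a nilpotent basis of length at most $n-1$. For $n\geq 3$ this subgroup has step at most $n-2$. They asked whether it can be chosen abelian. Bru\`e, Naber and Semola \cite{BNS} gave a negative answer for $n\ge 9$, by realizing degree-two extensions of the two-step Heisenberg groups $H_3(\Z/k\Z)$. This leaves the true bound on the step somewhere between $2$ and $n-2$.

We determine it by means of the metacyclic groups
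\begin{equation}
G_{k,p}:=\big\langle X,Y \,\big|\, X^{p^k}=Y^{p^{k-1}}=1,\ YXY^{-1}=X^{1+p}\big\rangle\cong \Z/p^k\Z\rtimes\Z/p^{k-1}\Z\, ,
\end{equation}
which have step $k$. They appear in \cite[Section 9, Example 2]{KW} as groups that are excluded when $k$ is too large compared with $n$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\ge 7$.
\begin{enumerate}
\item Both bounds of Kapovitch and Wilking are optimal. There is no constant $C$ such that the fundamental group of every closed $n$-manifold with $\Ric>0$ has a subgroup of index at most $C$ which is nilpotent of step at most $n-3$, or which has a nilpotent basis of length at most $n-2$.
\item For all sufficiently large primes $p$, the least dimension of a closed manifold with $\Ric>0$ and fundamental group $G_{n-2,p}$ is exactly $n$. The same holds with $\Ric\ge 0$ in place of $\Ric>0$.
\end{enumerate}
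\end{theorem}

Theorem \ref{thm:main} rests on the next construction, in which the manifold is a singular torus fibration over a finite quotient of $S^3$.

\begin{theorem}\label{thm:construction}
For every $n\ge7$ and every prime $p\ge n-2$ there is a closed smooth Riemannian manifold $(M^n,g)$ with $\Ric_g\ge n-1$ and $\pi_1(M)\cong G_{n-2,p}$.
\end{theorem}

\begin{remark}
We do not determine the optimal step for $n=4,5,6$. The hypothesis $n\ge 7$ enters only through the choice of the collapsing circles in Section \ref{sec:structure}.
\end{remark}

\subsection*{Broader Mathematical Context}
If the dimension is not prescribed, every finitely generated virtually nilpotent group is the fundamental group of an open manifold with $\Ric\geq0$, by work of Wei \cite{Wei} and Wilking \cite{Wil}. Dimensional restrictions in the open case are studied in \cite{NPZ}. For nonnegative sectional curvature, Fukaya and Yamaguchi \cite{FY} conjectured that there is an abelian subgroup of bounded index, and a nilpotent one exists by \cite{KPT}. Our examples do not bear on that conjecture.

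Several ingredients of the proof have a history. Collapsing a short circle around a point while keeping $\Ric\ge0$ is the surgery of Sha and Yang \cite{SY}; see also Anderson's use of the Schwarzschild metric in \cite{An}. Our model near the singular fibers is a Ricci-positive approximation of the periodic Schwarzschild metric of Myers \cite{My} and Korotkin--Nicolai \cite{KN}, which has recently been used for other curvature problems in \cite{Diam,Pinch}. Torus fibrations with unipotent monodromy around a graph are familiar from \cite{Gr}, and the conformal perturbations are in the spirit of \cite{Au,Eh}. From \cite{BNS} we take the idea of letting an abelian quotient of the group act on $S^3$, with the commutator subgroup carried by small fibers.

\section{Preliminaries}

Throughout, $m:=n-3\ge4$, $p\ge m+1$ is prime, $q:=p^{m-1}$ and $G:=G_{m+1,p}$.

\subsection{Metacyclic Groups}
The lower central series of $G$ is $G\supset\langle X^p\rangle\supset\langle X^{p^2}\rangle\supset\cdots$, so $G$ has step $m+1=n-2$. Put $A:=\langle X^p\rangle$ and $K:=G/A\cong\Z/p\Z\times\Z/pq\Z$. With $e_1,\dots,e_m$ the standard basis of $\Z^m$ and $e_{m+1}:=0$, define
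\begin{equation}
\chi:\Z^m\to A\, ,\quad \chi(e_i):=X^{p^i}\, ,\qquad \Lambda:=\ker\chi\, ,\qquad Je_i:=e_i+e_{i+1}\, .
\end{equation}
Then $\chi(Jv)=Y\chi(v)Y^{-1}$. The elements $X$ and $Y^q$ centralize $A$.

Let $F_i$ be the sublattice spanned by $e_i,\dots,e_m$. The \emph{leading index} and \emph{leading coefficient} of a nonzero vector are the position and the value of its first nonzero coordinate. Exactly $r$ leading indices occur in a sublattice of rank $r$. Let $\cU$ be the group of lower triangular unipotent integer matrices, and $\cU(q)$ the subgroup of those congruent to $1$ modulo $q$. Since $p>m-1$, the binomial formula gives $J^q\in\cU(q)$. Since $qF_2\subset\Lambda$, the group $\cU(q)$ acts trivially on $\Z^m/\Lambda$.

\subsection{Transvections}
Let $\cT\subset\cU(q)$ consist of the matrices $T(v,\lambda):=1+v\otimes\lambda$ where, for some $j$, the vector $v$ lies in $qF_{j+1}$ and the integer covector $\lambda$ vanishes on $F_{j+1}$. This set is invariant under conjugation by $\cU$.

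\begin{lemma}\label{lem:presentation}
The group $\cU(q)$ has a presentation with generating set $\cT$ such that the generators occurring in any one relation fix a common sublattice of rank $m-2$.
\end{lemma}

\begin{proof}
Call $T(qce_i,e_j^*)$ elementary if $i>j$ and $c\in\Z$. Take the relations
\[
T(v,\lambda)T(v',\lambda)=T(v+v',\lambda)\, ,\qquad T(v,\lambda)T(v,\lambda')=T(v,\lambda+\lambda')\, ,
\]
with a common $j$ in each, and the relations expressing the commutator of two elementary matrices as an elementary matrix. The generators in each relation fix the common kernel of two covectors. The first two families turn any word into a word in elementary matrices. Collecting commutators then turns it into a product with one factor for each pair $i>j$, in a fixed order of increasing $i-j$. Such a product is determined by the matrix it represents.
\end{proof}

\subsection{Primitive Vectors}
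Two vectors $c,c'$ are part of a basis of $\Z^m$ exactly when $c\wedge c'$ is primitive. Since $\Z^m/\Lambda$ is cyclic, every saturated sublattice $L\subset\Z^m$ has a basis with all but one element in $\Lambda$. Hence $\Lambda$ is generated by $m$ primitive vectors. Moreover, if $L$ has rank at least two, then $L\cap\Lambda$ contains infinitely many pairwise nonparallel primitive vectors.

\begin{lemma}\label{lem:primitive}
\begin{enumerate}
\item Let $c,d$ be independent vectors in a lattice, with $c$ primitive, and let $D$ be a nonzero $2\times2$ minor of $(c,d)$. Then $c+Nd$ is primitive for all $N\in D\Z$.
\item Let $L\subset\Z^m$ be saturated of rank at least $3$, and let $c,c'\in L$ be primitive. Outside any given finite union of $2$-planes there is $c''\in L\cap\Lambda$ with $c''\wedge c$ and $c''\wedge c'$ primitive.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A prime dividing $c+Nd$ divides $D$, hence $N$, hence $c$.

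(2) Pick $f\in L\cap\Lambda$ parallel to neither $c$ nor $c'$. Let $\Sigma$ be the set of primes dividing $f\wedge c$ or $f\wedge c'$. Modulo any prime, the image of $L\cap\Lambda$ has dimension at least two, so it is not a union of two lines. By the Chinese remainder theorem there is $f'\in L\cap\Lambda$ such that $f'\wedge c$ and $f'\wedge c'$ are nonzero modulo each prime in $\Sigma$, and $(f,f',c)$, $(f,f',c')$ are independent triples.

Let $D$ be the product of a nonzero minor of $(f\wedge c,f'\wedge c)$ and one of $(f\wedge c',f'\wedge c')$. Let $N_1$ be the product of the primes in $\Sigma$, and $N_2$ the product of the other primes dividing $D$. Checking one prime at a time, $c'':=N_1f+N_2f'$ has both wedge products primitive. By (1), this persists when we add a suitable large multiple of a generic vector of $L\cap\Lambda$, which moves $c''$ off the given planes.
\end{proof}

\subsection{Curvature Formulas}
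Put $\cL v:=(n-2)\Hess v+(\Delta v)g$. In dimension $n$,
\begin{equation}\label{eq:conformal}
\Ric_{e^{-2v}g}=\Ric_g+\cL v+(n-2)(dv^2-|dv|^2g)\, .
\end{equation}
We fix $\nu:=1-\frac1{2n}$. On flat $\R^2\times\R^{n-2}$, with $x\in\R^2$,
\begin{equation}\label{eq:gain}
\cL|x|^\nu\ge\nu\big(\nu-(n-2)(1-\nu)\big)|x|^{\nu-2}\ge\tfrac14|x|^{\nu-2}\, .
\end{equation}

Let $U,W$ be functions on a three-manifold with metric $h$, and let $S:=U+lW$. The Ricci tensor of $e^{-2S}h+e^{2U}d\theta^2+e^{2W}g_{\R^l}$ is block diagonal. On the base it equals
\begin{equation}\label{eq:base}
\Ric_h+(\Delta_hS)h-dS^2-dU^2-l\,dW^2\, .
\end{equation}
On unit vectors in the $\theta$ and $\R^l$ directions it equals $-e^{2S}\Delta_hU$ and $-e^{2S}\Delta_hW$ respectively.

A family of metrics has \emph{bounded geometry at scale $\fs$} if, after division by $\fs^2$, local covers have charts of definite size with uniform ellipticity and $C^3$ bounds. A perturbation of small $C^2$ norm $\epsilon$ in these charts changes the Ricci tensor by $O(\epsilon\fs^{-2})$. Finally, $\zeta$ denotes a fixed smooth cutoff with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$.

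\section{Structure of $M$}\label{sec:structure}

\subsection{Sketch of Construction}
The manifold $M$ fibers over $S^3/K$ with generic fiber $T^m=\R^m/\Z^m$, and the monodromy along $Y$ is $J$. As $J$ has infinite order, the fibration must have singular fibers. We place them over a graph, and collapse a circle of the fiber along each edge and around each vertex. Such a circle must be primitive, for smoothness, and must lie in $\Lambda$, so that $A$ survives in $\pi_1(M)$. There are many such circles because $A$ is cyclic. None of them is fixed by $J$, so the circle has to change from place to place.

Metrically, the fibers are very small, with each coordinate circle much shorter than the previous one. This makes the monodromy almost isometric. Near an edge the lengths must be ordered differently, and we reorder them along a long neck.

\subsection{The Base and the Monodromy}
Let $K$ act on $S^3\subset\mathbb{C}^2$ by
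\[
X(z_1,z_2)=(e^{2\pi i/p}z_1,z_2)\, ,\qquad Y(z_1,z_2)=e^{2\pi i/pq}(z_1,z_2)\, ,
\]
and let $B:=S^3/K$ be the quotient orbifold. It has two singular circles, whose isotropy groups have order $p$ and are generated by $X$ and $XY^{-q}$.

\begin{lemma}\label{lem:graph}
There are a finite graph $\cG$ in the regular part of $B$ and a flat $\Z^m$-bundle over $B\setminus\cG$, with monodromy $\hol$ in $\langle J,\cU(q)\rangle$, such that:
\begin{enumerate}
\item $\hol$ is trivial on the isotropy groups, and induces on $\Z^m/\Lambda\cong A$ the conjugation action of $K$;
\item the monodromy around each edge is a nontrivial element of $\cT$;
\item the local monodromy group at each vertex fixes a sublattice of rank $m-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $z_1^p-z_2^p$ is invariant under $X$, and $Y$ multiplies it by $e^{2\pi i/q}$. Its zero set projects to a circle $C$ in the regular part of $B$. The argument of its $q$-th power defines $\deg:\pi_1^{\rm orb}(B\setminus C)\to\Z$. Modulo $q$ this is the exponent of $Y$ in $K$. It vanishes on torsion and equals $q$ on a meridian of $C$. Thus $J^{\deg}$ satisfies (1).

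We now modify the flat bundle in a tube around $C$. Cut the tube into a cylinder $[0,1]\times D^2$, and let $J^b$ be the monodromy along a longitude. Write $J^q=T_1\cdots T_s$ with $T_i\in\cT$. Conjugating each letter by $J^b$ gives a second word for $J^q$. Lemma \ref{lem:presentation} provides a van Kampen diagram between the two words. Draw its dual graph in the horizontal rectangle $[0,1]\times[-1,1]\times\{0\}$. Its edges are labeled by elements of $\cT$, its vertices by relations, and the two words are read on the two ends.

Cut the trivial bundle along the vertical strips below the edges, and reglue using the labels. This gives a flat bundle on the complement of the graph, with monodromy $J^q$ around the cylinder. Its restrictions to the two end discs are identified by $J^b$. After closing up the cylinder, it agrees with the old bundle on the boundary torus. Nothing has changed modulo $\cU(q)$, so (1) persists. Deleting the edges with trivial label gives (2) and (3).
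\end{proof}

We subdivide $\cG$ so that every edge is an arc with distinct endpoints. We use only bases of the flat bundle obtained by parallel transport. Then $\Lambda$, leading indices and leading coefficients are well defined.

The \emph{holes} $\alpha$ are the vertices of $\cG$, one point on each singular circle, and $2m$ \emph{free holes}. The latter lie in a small ball $O$ away from $\cG$ and the singular circles. Let $B^*$ be $B$ minus small open balls around the holes, with boundary components $\partial_\alpha$. Let $L_\alpha$ be the lattice fixed by the local monodromy at $\alpha$. It has rank at least $m-2\geq2$.

Along an edge $\eta$ we fix a basis and write the monodromy as $T(v_\eta,\lambda_\eta)$ with $\lambda_\eta$ primitive. Let $j(\eta)$ be the largest $j$ with $\lambda_\eta(e_j)\neq0$. We take this value positive. Then $v_\eta\in\Lambda\cap F_{j(\eta)+1}$. The lattice $L_\eta:=\ker\lambda_\eta$ has rank $m-1\ge3$ and contains $L_\alpha$ for both endpoints $\alpha$. Its leading indices are all those different from $j(\eta)$.

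\subsection{The Collapsing Circles}\label{ss:circles}
We make the following choices, in this order.
\begin{itemize}
\item Nonzero vectors $d_\alpha\in L_\alpha\cap\Lambda$, with leading index denoted $i(\alpha)$. At the free holes we use each $p^me_i$ twice.
\item Nonzero vectors $d_\eta\in L_\eta\cap\Lambda$ whose leading index $i(\eta)$ differs from those of both endpoints. All the vectors $d$ are taken with positive leading coefficient $\bar d$.
\item Primitive vectors $c_\alpha\in L_\alpha\cap\Lambda$, parallel neither to $d_\alpha$ nor to an adjacent $d_\eta$. The two free holes of index $i$ receive the same vector, and these $m$ vectors generate $\Lambda$. They are not parallel to the $e_i$, since $e_i\notin\Lambda$.
\item By Lemma \ref{lem:primitive}(2), vectors $c_\eta\in L_\eta\cap\Lambda$ such that, at both endpoints, $c_\eta\wedge c_\alpha$ is primitive and $c_\eta$ lies outside the planes spanned by $(c_\alpha,d_\eta)$ and $(c_\alpha,d_\alpha)$.
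\end{itemize}

Now introduce a small parameter $\eps>0$, and put
\begin{equation}
\tau:=\eps^{-1/10}\, ,\qquad t:=e^{-\tau}\, .
\end{equation}
Constants are independent of $\eps$ unless stated otherwise. The collapsing circles are
\[
\xi_\eta:=c_\eta+N_\eta d_\eta\, ,\qquad \xi_\alpha:=c_\alpha+N_\alpha d_\alpha\, ,
\]
with integers chosen as follows. Apply Lemma \ref{lem:primitive}(1) to the pairs $(c_\eta\wedge c_\alpha,d_\eta\wedge c_\alpha)$. It gives $N_\eta\in[\eps^{-m-1},2\eps^{-m-1}]$ such that, at both endpoints, $\xi_\eta\wedge c_\alpha$ is primitive and $\xi_\eta,c_\alpha,d_\alpha$ are independent.

Apply it again, to the pairs $(c_\alpha,d_\alpha)$ and $(\xi_\eta\wedge c_\alpha,\xi_\eta\wedge d_\alpha)$. We obtain a positive multiple $D\le\eps^{-C}$ of $p$ such that all $\xi_\alpha$ and all adjacent products $\xi_\eta\wedge\xi_\alpha$ are primitive when $N_\alpha\in D\Z$. Since $t$ is smaller than any power of $\eps$, we can choose such $N_\alpha$ with
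\begin{equation}\label{eq:length}
t\,\eps^{i(\alpha)}N_\alpha\bar d_\alpha=1+O(\eps)\, .
\end{equation}
For the two free holes of index $i$ we take values differing by $D$. Then the $\xi_\alpha$ of the free holes generate $\Lambda$. Note also that $\xi_\alpha\equiv c_\alpha$ modulo $p$.

\subsection{$M$ as a Singular $T^m$ Bundle over $B$}\label{ss:manifold}

\emph{Away from the graph.} Let $B^\circ$ be $B^*$ minus open tubes around the edges. We construct an affine $T^m$-orbibundle $M^\circ\to B^\circ$ with linear monodromy $\hol$ and smooth total space. We also construct a homomorphism $\Pi:\pi_1(M^\circ)\to G$ which restricts to $\chi$ on the fiber and covers $\pi_1^{\rm orb}(B^\circ)\to K$.

The singular set of $B^\circ$ consists of two arcs. Consider one of them, with endpoints on $\partial_\alpha$, and lift a generator of its isotropy group to $\hat\mu\in G$. This element centralizes $A$, and $\hat\mu^p\in A$. The solutions $w$ of $\chi(w)=\hat\mu^p$ form a coset of $\Lambda$, which projects modulo $p$ onto an affine space of dimension $m-1\ge3$. So we can choose $w$ which, modulo $p$, is not a multiple of either of the vectors obtained by transporting $c_\alpha$ from the two ends of the arc. Over a neighborhood of the arc take
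\[
(D^2\times[0,1]\times T^m)/(\Z/p\Z)\, ,
\]
where the generator rotates $D^2$ and translates by $w/p$. This is a manifold with fundamental group $\Z^m+\Z w/p$. Define $\Pi(w/p):=\hat\mu$.

The rest of $B^\circ$ is obtained by attaching $1$- and $2$-handles. Over a $1$-handle we glue by the linear map prescribed by $\hol$. If a new generator appears, we send it to any lift of its image in $K$. This is consistent by Lemma \ref{lem:graph}(1). Over the attaching circle of a $2$-handle the bundle is trivial, and $\Pi$ sends any section into $A$. Since $\chi$ is onto, some section lies in $\ker\Pi$, and we use it to extend the bundle. None of this depends on $\eps$.

\medskip
\emph{Over the edges.} Let $\cP:=\R^2\times\R/\Z$, with cylindrical coordinates $(r,\varphi,z)$, and let $\rho$ be the distance from the origin $o$. Over $\{r\ge1\}$ consider the circle bundle with local connection form $\omega=\frac{\varphi}{2\pi}dz$. It extends to $\cP\setminus\{o\}$, with degree $\pm1$ on small spheres around $o$. We extend the connection so that on $\{\rho\le1/2\}$ it is pulled back radially from $S^2$.

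Drop the subscript from $v_\eta$ and $\lambda_\eta$. The vector $v$ defines an associated principal bundle with fiber $(L_\eta\otimes\R)/L_\eta$. Choosing a complement of $L_\eta$, we combine the fiber coordinates and $z$ into local coordinates $y\in\R^m$ with $\lambda(y)=z$. The $\R^m$-valued form
\begin{equation}\label{eq:theta0}
\Theta_0:=dy+v\,\omega
\end{equation}
is globally defined. For $r\ge1$ it equals $(1+\frac{\varphi}{2\pi}v\otimes\lambda)dy$. There the total space is the linear $T^m$-bundle over an annulus with monodromy $T(v,\lambda)$.

Restrict to a large solid torus in $\cP$, remove a small ball around $o$, and collapse the circle $\xi_\eta$ over the new boundary sphere. Call the result $M_\eta$. Its fundamental group is $\Z^m/\langle v,\xi_\eta\rangle$. The zero section over a circle $\{r={\rm const}\}$ represents a multiple of $v$ before the collapse, because it comes from a section of the circle bundle. As above, $M^\circ$ has a section in $\ker\Pi$ over the meridian of $\eta$. Glue $[0,1]\times M_\eta$ to $M^\circ$, matching these two sections. Since $v,\xi_\eta\in\Lambda$, the homomorphism $\Pi$ extends.

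\medskip
\emph{At the holes.} The circle $\xi_\alpha$ acts on the boundary component over $\partial_\alpha$. The action is free: on the pieces $M_\eta$ because $\xi_\eta\wedge\xi_\alpha$ is primitive, and over the singular points by the choice of $w$. Collapsing these circles gives a closed smooth manifold $M$ of dimension $m+3=n$, and $\Pi$ extends again.

The homomorphism $\Pi:\pi_1(M)\to G$ is onto. The quotient of $\pi_1(M)$ by the image of the fiber group is $\pi_1^{\rm orb}(B^*)=K$. The free holes kill $\Lambda$, so this image has order at most $|A|$. Therefore
\begin{equation}\label{eq:pi1}
\pi_1(M)\cong G\, .
\end{equation}

\section{Proof of Theorem \ref{thm:construction}}

It remains to put a metric with $\Ric>0$ on $M$ when $\eps$ is small. We use three lemmas.

The first provides a background metric without monodromy. Let $\cN$ be the closed orbifold obtained from $B^*\times T^m$ by collapsing the coordinate circle $e_{i(\alpha)}$ over $\partial_\alpha$. Smooth functions on $B^*$ are smooth on $\cN$. An invariant metric is \emph{diagonal} if it has the form $\gamma+\sum f_i^2dy_i^2$, with $\gamma$ and $f_i$ defined on the orbit space.

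When an edge $\eta$ is fixed, we write $a:=i(\eta)$ and $b:=j(\eta)$. These indices differ from each other and from the indices of the endpoints. So the preimage of $\eta$ in $\cN$ is $Z_\eta\times T^2$, where $T^2$ is spanned by $e_a,e_b$ and $Z_\eta$ is a closed manifold of dimension $l:=m-1$.

\begin{lemma}\label{lem:background}
There are a constant $\delta>0$ and, for each edge, coordinates $(s,x)\in[0,1]\times\{|x|\le r_1\}$ on a tube around $\eta$ in $B^*$, a smooth function $u(s)$, and a smooth diagonal metric $g_\eta=\gamma_\eta+\sum_{i\ne a,b}f_{\eta,i}^2dy_i^2$ on $Z_\eta$, with the following property. For every small $r_0>0$ there is a diagonal metric $g_*=\gamma_*+\sum f_i^2dy_i^2$ on $\cN$, smooth and with $\Ric>0$ away from the sets $\{x=0\}$, such that
\[
g_*=e^{2u-2\delta|x|^\nu}\big(g_\eta+|dx|^2+dy_a^2+dy_b^2\big)\qquad\text{for }|x|\le r_0\, .
\]
\end{lemma}

The second lemma is the model near an edge. In its statement, $o(1)$ is uniform as $\beta\to0$.

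\begin{lemma}\label{lem:model}
For small $\beta>0$, let $\cP_\beta:=\{\rho\ge\beta/2,\ \log r\le\beta^{-6/5}\}\subset\cP$. On $\cP_\beta\times(\R/8\pi\beta\Z)\times\R^l$ there is a metric
\[
\hat g=\gamma+f^2d\theta^2+e^{2W}g_{\R^l}\, ,
\]
with $\gamma,f,W$ defined on $\cP_\beta$, which is smooth after the $\theta$-circle is collapsed over $\{\rho=\beta/2\}$. It has the following properties.
\begin{enumerate}
\item For $r\le2/\beta$ we have $f\le2$, $|dz|_\gamma\le2$ and $W=o(1)$.
\item For $r\ge2/\beta$ there is a radial coordinate $\sigma$, with $\log\sigma=(1+o(1))\log r$, such that
\[
\hat g=A_1d\sigma^2+\sigma^2d\varphi^2+A_2\sigma^{-4\beta}dz^2+A_3\sigma^{4\beta}d\theta^2+A_4g_{\R^l}\, .
\]
The functions $A_i(\sigma)-1$ and their first three derivatives in $\log\sigma$ are $o(1)$.
\item Let $\fs:=\beta$ for $r\le1$, $\fs:=r$ for $1<r<2/\beta$, and $\fs:=\sigma$ for $r\ge2/\beta$. Then $\hat g$ has bounded geometry at scale $\fs$, and $\Ric_{\hat g}\ge\beta^4\fs^{-2}$.
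\end{enumerate}
\end{lemma}

The third lemma makes the monodromy almost isometric. We identify the part of $M$ over $\{|x|\le r_1\}$ with $[0,1]\times M_\eta$, with the ends collapsed as above. For $r\ge1$, the radius $|x|$ is an increasing function of $r$, to be specified later, and $\varphi$ is the argument of $x$. Put
\begin{equation}
\ell_\xi:=t\,\eps^aN_\eta\bar d_\eta\, ,\qquad\ell_\lambda:=t\,\eps^b/\lambda(e_b)\, ,\qquad\text{so that}\quad1\le\ell_\xi/\ell_\lambda\le\eps^{-C}\, .
\end{equation}

\begin{lemma}\label{lem:coframe}
Away from the collapsed circles there is an $\R^m$-valued one-form $\Theta=(\Theta^1,\dots,\Theta^m)$ on $M$ with the following properties.
\begin{enumerate}
\item Over a fixed neighborhood of $\partial_\alpha$ we have $\Theta(\xi_\alpha)=e_{i(\alpha)}$.
\item Over the tube around $\eta$ we have $\Theta=\Phi(s)(dy+v\omega)$, where
\[
\Phi(s)\xi_\eta=\ell_\xi e_a\, ,\qquad e_b^*\circ\Phi(s)=\ell_\lambda\lambda\, ,\qquad|\Phi(s)v|\le C\eps\ell_\lambda\, ,
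\]
and $\Phi(s)\Phi(s_0)^{-1}=1+O(\eps)$ in $C^3$ for every $s_0$.
\item Fix $r_0>0$. Near each point of $B^*$ outside the tubes $\{|x|<r_0/2\}$ there are affine fiber coordinates $\bar y$ such that $\Theta=(1+O(\eps))d\bar y+O(\eps)$. The two error terms are a matrix and a vector-valued one-form on $B^*$, measured in $C^3$. Near $\partial_\alpha$ one has $\xi_\alpha=\partial/\partial\bar y_{i(\alpha)}$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Lemma \ref{lem:background}}

\emph{Step 1: a neck at each hole.} Near a hole, write the round metric as $dR^2/(1-R^2)+R^2g_{S^2}$. Fix a small $R_0$ such that the balls $\{R\le3R_0\}$ are disjoint, those of the free holes lie in $O$, and the edges meet the balls only radially at their endpoints. For $0<\mu\ll R_0$ consider
\[
\frac{dR^2}{V}+R^2g_{S^2}+f^2d\theta^2\, ,\qquad V:=1-R^2-\frac{2\mu}{R}\, ,\qquad f^2:=\frac{V}{1-R^2}\, .
\]
For a suitable period of $\theta$, this metric closes up smoothly at the first zero of $V$. Its Ricci eigenvalues in the $\theta$, radial and spherical directions are
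\[
\frac{3\mu(1+R^2)}{R(1-R^2)^2}\, ,\qquad\frac{3\mu(1+R^2)}{R(1-R^2)^2}+2f^2\, ,\qquad3-f^2\, .
\]
All are positive for $R\le R_0$.

For general $V$ and $f$, the first eigenvalue has the sign of $-(R^2\sqrt Vf')'$. Near $R_0$ the function $R^2\sqrt Vf'$ is positive, strictly decreasing, and of size $O(\mu)$. On $[R_0,2R_0]$ we cut off the term $2\mu/R$ in $V$. We continue $R^2\sqrt Vf'$ to a smooth function of size $O(\mu)$ in $C^1$, with negative derivative for $R<2R_0$, and vanishing for $R\ge2R_0$. This defines $f$. On the annulus, the other two eigenvalues are $2+O(\mu)$. Rescaling $\theta$, we arrange $f=1$ for $R\ge2R_0$.

Insert this neck at every hole, with $\theta=y_{i(\alpha)}$, and keep the other circles flat and of the same period. After scaling the whole metric, the period is $1$. We obtain a diagonal metric $\gamma+\sum f_i^2dy_i^2$ on $\cN$ with $\Ric\ge0$. At each point, the kernel of $\Ric$ is spanned by those $\partial_{y_i}$ for which the point lies in no open neck $\{R<2R_0\}$ of index $i$. At such points $f_i-1$ vanishes to infinite order.

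\medskip
\emph{Step 2: strict positivity.} Fix a closed ball $O_0\subset O$ outside the necks. Let $u_0$ be an invariant function on $\cN$ with $\Delta u_0=-1$ outside the preimage of $O_0$.

For each $i$ choose a smooth closed topological ball in $O\cap{\rm int}\,B^*$ which contains $O_0$ in its interior and whose interior meets a free neck of index $i$. Choose a defining function $\phi_i$, positive inside, whose critical points all lie in that neck. Put $\psi_i:=-C'e^{-C''/\phi_i}$ inside and $\psi_i:=0$ outside. If first $C''$ and then $C'$ is large, then $\Delta(u_0+\psi_i)<0$ outside the open necks of index $i$.

Consider the metrics $e^{2\epsilon u_0}\big(\gamma+\sum e^{2\epsilon\psi_i}f_i^2dy_i^2\big)$. On the kernel from Step 1, the derivative of $\Ric$ at $\epsilon=0$ is diagonal, with entries $-\Delta(u_0+\psi_i)>0$. By compactness, a small $\epsilon>0$ gives a metric $g_0$ with $\Ric>0$.

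\medskip
\emph{Step 3: straightening along the edges.} Near $Z_\eta\times T^2$ we have $g_0=e^{2\epsilon u_0}(g'+dy_a^2+dy_b^2)$, where $g'$ is diagonal. Let $g_\eta$ and $u$ be the restrictions of $g'$ and $\epsilon u_0$ to $Z_\eta$. The normal exponential map of $Z_\eta$ for $g'$ gives invariant coordinates in which
\[
g_0=g_1+O(|x|)\, ,\qquad g_1:=e^{2u}\big(g_\eta+|dx|^2+dy_a^2+dy_b^2\big)\, .
\]
By \eqref{eq:gain}, $\cL|x|^\nu\ge c|x|^{\nu-2}$ on a small tube $\{|x|\le r_1\}$. Let $v_0$ be $\delta|x|^\nu$ on these tubes, cut off to zero outside them. By \eqref{eq:conformal}, $e^{-2v_0}g_0$ has $\Ric>0$ away from $\{x=0\}$ if $\delta$ is small.

Now replace $g_0$ by $\zeta(|x|/r_0)g_0+(1-\zeta(|x|/r_0))g_1$. Uniformly in $r_0$, this metric is $g_1+O(|x|)$ with bounded first derivatives, and its Ricci tensor is at least $-C/|x|$. On $\{|x|\le2r_0\}$, multiplication by $e^{-2v_0}$ adds at least $c\delta|x|^{\nu-2}$. This term dominates for small $r_0$, since $\nu<1$. The resulting metric is $g_*$. \qed

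\subsection{Proof of Lemma \ref{lem:model}}

Let $h_0$ be the flat metric on $\cP$, and let $\Gamma$ solve $\Delta\Gamma=4\pi\delta_o$, normalized by
\[
\Gamma=-\rho^{-1}+O(\rho^2)\ \text{ near }o\, ,\qquad\Gamma=2\log r+c_0+O(e^{-2\pi r})\ \text{ as }r\to\infty\, .
\]
The second expansion also holds for derivatives. We cut off its exponentially small term on $1/\beta\le r\le2/\beta$, keeping the name $\Gamma$. The resulting errors in the estimates below are $O(e^{-1/\beta})$.

\medskip
\emph{Step 1: the region $\rho\ge1/5$.} A dot denotes $r\,\partial_r$. Set $\kappa:=\beta^{3/2}$ and
\[
\psi:=\tfrac12\log(1+r^2)\, ,\qquad\Psi:=\int_0^r\psi\,\frac{dr}{r}\, ,\qquad H:=\kappa\psi+\beta^3\Psi\, .
\]
These are smooth functions of $r^2$ vanishing at $0$. With $\varpi:=r^2/(1+r^2)$ and $E:=2\kappa/(1+r^2)+\beta^3$, we have on $\cP_\beta$
\begin{equation}\label{eq:H}
\ddot\Psi=\varpi\, ,\qquad\ddot H=\varpi E\, ,\qquad E\le3\kappa\, ,\qquad0\le\dot H\le C\kappa\varpi\, .
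\end{equation}
Let $I:=(l+2)H$ and $Q:=C_0\kappa\Psi$, where $C_0$ is a large constant. Define
\[
h:=e^{-2Q-2I}dr^2+e^{-2Q}r^2d\varphi^2+e^{-2I}dz^2\, ,\qquad U:=\beta\Gamma-H\, ,\qquad W:=-H\, ,
\]
and $\hat g:=e^{-2S}h+e^{2U}d\theta^2+e^{2W}g_{\R^l}$ with $S:=U+lW$. These formulas are smooth across $r=0$.

Put $\mathcal V:=re^{-Q-I}$. For radial functions, $\Delta_h$ is $\mathcal V^{-2}(r\partial_r)^2$. The eigenvalues of $\mathcal V^2\Ric_h$ in the $r,\varphi,z$ directions are
\[
\ddot Q+\ddot I-2(1-\dot Q)\dot I\, ,\qquad\ddot Q\, ,\qquad\ddot I\, .
\]
We compute $e^{-2S}\mathcal V^2\varpi^{-1}\Ric_{\hat g}$ in an orthonormal frame, using \eqref{eq:base} and \eqref{eq:H}. If the terms containing $\Gamma$ are omitted, it is diagonal. Its entries are $E$ in the $z$, $\theta$ and $\R^l$ directions. In the $r$ and $\varphi$ directions they are at least $(C_0-C)\kappa$, with $C$ independent of $C_0$ once $\beta$ is small. Fix $C_0:=C+3$.

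The omitted terms are of two kinds. Those linear in $\Gamma$ are multiples of
\[
\beta\,\mathcal V^2\varpi^{-1}\Delta_h\Gamma=\beta(1+r^2)(e^{-2Q}-1)\,\partial_z^2\Gamma=O(\beta\kappa e^{-r})\, .
\]
Those coming from $dS^2+dU^2$ are $O(\beta^2)$ in the $rr$ entry, and $O(\beta^2e^{-r})$ in the $rz$ and $zz$ entries. Since $\beta^2=o(\kappa)$, all of them are absorbed, and
\begin{equation}\label{eq:outer}
\Ric_{\hat g}\ge\tfrac12E\,\frac{e^{2S+2Q+2I}}{1+r^2}\, .
\end{equation}

For $r\le2/\beta$, the functions $H,Q,S$ are $o(1)$. For $r\ge2/\beta$ put $\sigma:=re^{-Q-S}$. On this part of $\cP_\beta$,
\[
H+|\dot Q|+|\dot S|=O(\beta^{3/10})\, ,\qquad\beta(|Q|+|S|)=O(\beta^{1/10})\, ,
\]
and the higher logarithmic derivatives of $H,Q,S$ are $o(1)$ as well. Hence $d\log\sigma/d\log r=1+o(1)$ and $\sigma^\beta=(1+o(1))r^\beta$. This gives (1), (2) and bounded geometry in the present region. By \eqref{eq:outer}, $\Ric_{\hat g}\ge c\beta^3\fs^{-2}$ for $r>1$ and $\Ric_{\hat g}\ge c\kappa$ for $r\le1$.

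\medskip
\emph{Step 2: the region $\rho\le1/4$.} On $1/5\le\rho\le1/4$, the metric of Step 1 is
\[
g_{\rm flat}+2\beta\Gamma(d\theta^2-h_0)+\kappa h_1+O(\beta^2)\, .
\]
Here $h_1$ is independent of $\beta$, smooth on $\{r\le1\}$ including $o$, and $O(r^2)$. The computation of Step 1 without $\Gamma$ shows that its linearized Ricci tensor $\Ric'(h_1)$ is positive definite. The smooth tensor $h_2:=2(\Gamma+\rho^{-1})(d\theta^2-h_0)$ is $O(\rho^2)$, and $\Ric'(h_2)=0$.

Consider the product of the Riemannian Schwarzschild metric with $\R^l$,
\[
g_S:=\Big(\frac{1-\beta/2\rho}{1+\beta/2\rho}\Big)^2d\theta^2+\Big(1+\frac{\beta}{2\rho}\Big)^4h_0+g_{\R^l}\, .
\]
It is Ricci flat, and closes up smoothly at $\rho=\beta/2$ when $\theta$ has period $8\pi\beta$. Its area radius $R:=\rho(1+\beta/2\rho)^2$ is smooth and satisfies $\Hess R\ge0$, $|dR|\le1$ and $\Delta R=(1+|dR|^2)/R$. Therefore
\begin{equation}\label{eq:gainS}
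\cL R^\nu\ge\nu\big(1-(n-2)(1-\nu)\big)R^{\nu-2}\ge\tfrac14R^{\nu-2}\, .
\end{equation}

Let $g':=g_S+\zeta(\beta^{-2/3}\rho)(\beta h_2+\kappa h_1)$. Its Ricci tensor vanishes for $\rho\le\beta^{2/3}$, and is $O(\beta)$ for $\rho\le2\beta^{2/3}$. For larger $\rho$ it equals $\kappa\Ric'(h_1)+O(\beta^2/\rho)$. Indeed, $g_S-g_{\rm flat}=O(\beta/\rho)$ and $\beta h_2+\kappa h_1=O(\beta\rho^2)$, with the corresponding bounds on derivatives.

Now take $e^{-2v_1}g'$, where $v_1:=c_1\kappa R^\nu(1-\zeta(20\rho))$. For $\rho\le1/20$, by \eqref{eq:conformal} and \eqref{eq:gainS}, the conformal factor adds at least $cc_1\beta^{3/2}/\rho$ to the Ricci tensor. This dominates $\beta^2/\rho$. It also dominates $\beta$ where $\rho\le2\beta^{2/3}$. For $\rho\ge1/20$ the factor contributes $O(c_1\kappa)$, which is absorbed by $\kappa\Ric'(h_1)$ if $c_1$ is a small constant. So $\Ric\ge c\kappa$ throughout.

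On $1/5\le\rho\le1/4$ this metric differs from that of Step 1 by $O(\beta^2)$ in $C^3$. We interpolate with a fixed cutoff, keeping $\Ric\ge c\kappa\geq\beta^2$. The result has the required form, satisfies (1), and has bounded geometry at scale $\beta$ for $r\le1$. \qed

\subsection{Proof of Lemma \ref{lem:coframe}}

The group of real lower triangular unipotent matrices is contractible, and affine connections can be patched together. Hence the forms \eqref{eq:theta0} extend to a form $\Theta_0$, independent of $\eps$, which outside the tubes is locally $\Phi_0(dy+\mathfrak a)$. Here $\Phi_0$ is a lower triangular unipotent matrix function and $\mathfrak a$ is a vector-valued one-form, both defined on the base. Near the singular arcs we take them invariant under the isotropy group.

Let $D_\eps:={\rm diag}(\eps,\eps^2,\dots,\eps^m)$ and $\Theta_1:=tD_\eps\Theta_0$. Conjugation by $D_\eps$ takes any bounded family of lower triangular unipotent matrices to $1+O(\eps)$. So $\Theta_1$ has the form required in (3), with $\bar y:=tD_\eps\Phi_0y$ and $\Phi_0$ frozen at the given point.

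By \eqref{eq:length} and the choice of $N_\eta$,
\[
\Theta_1(\xi_\alpha)=e_{i(\alpha)}+O(\eps)\, ,\quad\ell_\xi^{-1}tD_\eps\xi_\eta=e_a+O(\eps)\, ,\quad\ell_\lambda\lambda\circ(tD_\eps)^{-1}=e_b^*+O(\eps)\, .
\]
The first estimate holds in $C^3$ near $\partial_\alpha$. Over the tubes all three quantities are constant, and the covector annihilates the two vectors. Also $|tD_\eps v|\le C\eps\ell_\lambda$, because $v\in F_{b+1}$.

We look for $\Theta=\Phi_1\Theta_1$, with $\Phi_1=1+O(\eps)$ a matrix function on $B^*$, such that the three errors above vanish wherever they are defined. Locally such a matrix exists, because the indices $i(\alpha),a,b$ are distinct. Take the prescribed vectors as columns of $\Phi_1^{-1}$. For the remaining columns take the standard basis vectors, corrected over the tubes by multiples of $e_b$ so that the condition on the covector holds. Over the tubes these local solutions are constant.

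The conditions are affine in $\Phi_1$. We may therefore patch the local solutions with a fixed partition of unity that depends only on $s$ in the tubes. This gives (1) and (2). For (3), multiply $\bar y$ by the value of $\Phi_1$ at the given point. \qed

\subsection{Gluing the Metrics}

We choose $r_0$ below, independently of $\eps$, and then let $\eps\to0$.

\medskip
\emph{Away from the edges.} Outside the tubes $\{|x|<r_0/2\}$ define
\[
g^{\rm out}:=\gamma_*+\sum_if_i^2(\Theta^i)^2\, .
\]
In the coordinates of Lemma \ref{lem:coframe}(3), this metric converges in $C^2$ to $g_*$. This remains true across the collapsed circles over $\partial_\alpha$. Indeed, with $i=i(\alpha)$, the coordinate $\bar y_i$ is an angle of period one, as on $\cN$. By Lemma \ref{lem:coframe}(1), $d\bar y_i$ occurs only in $\Theta^i$, with coefficient one. So $g^{\rm out}-g_*$ is a sum of products of smooth one-forms on a local cover of $\cN$, among them $f_i^2d\bar y_i$, and each product has a factor $O(\eps)$. Hence $g^{\rm out}$ is smooth, and has $\Ric>0$ for small $\eps$.

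\medskip
\emph{Parameters at an edge.} Define $\beta$ and $\varrho$ by
\begin{equation}\label{eq:beta}
8\pi\beta\,e^{4\beta\tau}=\ell_\xi/\ell_\lambda\, ,\qquad\varrho:=\ell_\lambda e^{2\beta\tau}\, .
\end{equation}
Since $1\le\ell_\xi/\ell_\lambda\le\eps^{-C}$,
\begin{equation}\label{eq:sizes}
\eps^{1/10}\le\beta\le C\eps^{1/10}\log(1/\eps)\, ,\qquad\log(1/\varrho)=\tau+O(\log(1/\eps))\, .
\end{equation}
In particular $\eps/\beta=o(\beta^4)$, the number $\varrho$ is smaller than any power of $\beta$, and $\log(1/\varrho)=o(\beta^{-6/5})$. We can therefore realize the part of $M_\eta$ with $|x|\le r_0$ over $\cP_\beta$, setting $|x|:=\varrho\sigma$ for $r\ge2/\beta$.

On it define $g^{\rm in}:=e^{-2v_2}\tilde g$. Here $v_2:=\delta|x|^\nu\zeta(|x|/\beta^{10})$, extended by zero to $r\le2/\beta$, and
\[
\tilde g:=e^{2u}\Big\{\varrho^2\gamma+\varrho^2f^2\Big(\frac{8\pi\beta}{\ell_\xi}\Theta^a\Big)^2+e^{2W}\Big(\gamma_\eta+\sum_{i\ne a,b}f_{\eta,i}^2(\Theta^i)^2\Big)\Big\}\, ,
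\]
with $\gamma,f,W$ from Lemma \ref{lem:model}. The form $8\pi\beta\,\Theta^a/\ell_\xi$ has period $8\pi\beta$ on $\xi_\eta$, and the other components of $\Theta$ vanish on $\xi_\eta$. Together with Lemma \ref{lem:coframe}(1), this shows that $\tilde g$ is smooth across both kinds of collapsed circles, including where they meet.

Note that $\Theta^b=\ell_\lambda dz$. By \eqref{eq:beta}, the factor multiplying $\Theta^a$ and the length of $\Theta^b$ in the metric $\varrho^2\gamma$ are
\begin{equation}\label{eq:factors}
8\pi\beta\varrho f/\ell_\xi=e^{-2\beta\tau}f\, ,\qquad\ell_\lambda|dz|_\gamma/\varrho=e^{-2\beta\tau}|dz|_\gamma\, .
\end{equation}
For $r\ge2/\beta$, both equal $(1+o(1))|x|^{2\beta}$, by Lemma \ref{lem:model}(2) and \eqref{eq:sizes}. By Lemma \ref{lem:model}(1), both are at most $2$ everywhere.

\medskip
\emph{Curvature near an edge.} Fix a point with edge coordinate $s_0$, and put $\bar y:=\Phi(s_0)y$. Then
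\begin{equation}\label{eq:split}
\Theta=d\bar y+\big(\Phi(s)\Phi(s_0)^{-1}-1\big)d\bar y+\Phi(s)v\,\omega\, .
\end{equation}
Suppose that we keep only $d\bar y$, freeze $u$, and replace $g_\eta$ by its Euclidean approximation in normal coordinates. Then $\tilde g$ becomes $e^{2u(s_0)}\varrho^2\hat g$, with $\theta=8\pi\beta\bar y_a/\ell_\xi$. We estimate the error in $C^2$ at scale $\varrho\fs$.

Freezing $u$ and $g_\eta$ costs $O(\varrho\fs)$. The matrix in the second term of \eqref{eq:split} is also $O(\varrho\fs)$ at this scale. By Lemma \ref{lem:coframe}, that term has no $b$-component and does not involve $d\bar y_a$. Near an end $\alpha$, it does not involve $d\bar y_{i(\alpha)}$ either. The forms $d\bar y_i$ which do occur have bounded length, and the $a$-component enters the metric with a bounded factor, by \eqref{eq:factors}. So this term costs $O(\varrho\fs)$.

The third term also has no $b$-component, and $|\Phi(s)v|\le C\eps\ell_\lambda$. For $r\ge1$ we have $\omega=\frac{\varphi}{2\pi}dz$ with $\varphi$ bounded, so by \eqref{eq:factors} it costs $O(\eps)$. For $r\le1$, in suitable local gauges, $\omega$ is $O(1/\beta)$ together with its derivatives at scale $\beta$. As $\ell_\lambda\le\varrho$, it costs $O(\eps/\beta)$ there. These estimates hold across the collapsed circles, for the same reason as for $g^{\rm out}$. Lemma \ref{lem:model}(3) now gives
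\begin{equation}\label{eq:inner}
\Ric_{\tilde g}\ge\frac{c\beta^4-C\eps/\beta-C\varrho\fs}{(\varrho\fs)^2}\ge\frac{c\beta^4/2-C\varrho\fs}{(\varrho\fs)^2}\, ,
\end{equation}
with constants independent of $r_0$ and $\eps$.

Where $\varrho\fs\le2\beta^{10}$, the right-hand side is at least $c\beta^4/(4(\varrho\fs)^2)$. The conformal factor is a perturbation of size $O(\beta^{10\nu})=o(\beta^4)$ there, so $\Ric_{g^{\rm in}}>0$.

In the remaining region $\varrho\fs=|x|$. At this scale, by Lemma \ref{lem:model}(2), $\tilde g$ is $(O(|x|)+o(1))$-close to a constant multiple of the flat metric on $\R^2\times\R^{n-2}$. By \eqref{eq:conformal}, \eqref{eq:gain} and \eqref{eq:inner},
\[
\Ric_{g^{\rm in}}\ge c\delta|x|^{\nu-2}-C|x|^{-1}\, ,
\]
provided that $r_0$ and $\eps$ are small. We now fix $r_0$ so small that this is positive for $|x|\le r_0$, and that Lemma \ref{lem:background} applies.

\medskip
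\emph{Conclusion.} On $r_0/2\le|x|\le r_0$, both quantities in \eqref{eq:factors} tend to $1$. By Lemma \ref{lem:model}(2) and Lemma \ref{lem:background}, both $g^{\rm in}$ and $g^{\rm out}$ converge there to $g_*$, in $C^2$ in the coordinates $\bar y$. Interpolating with a fixed cutoff gives, for small $\eps$, a smooth metric on $M$ with $\Ric>0$. After scaling, $\Ric\ge n-1$. Together with \eqref{eq:pi1}, this proves Theorem \ref{thm:construction}. \qed

\section{Proof of Theorem \ref{thm:main}}

We use the following result of Kapovitch and Wilking \cite[Theorem 7(a)]{KW}. For each $d$ there is $C(d)$ such that, if a closed $d$-manifold has $\Ric>-(d-1)$, diameter at most $1$ and finite fundamental group, then that group has a subgroup of index at most $C(d)$ with a nilpotent basis of length at most $d-1$. By scaling, it applies whenever $\Ric\ge0$ and $\pi_1$ is finite.

A group with a nilpotent basis $b_1,\dots,b_j$, $j\ge2$, has step at most $j-1$. Indeed, the subgroups $\langle b_1,\dots,b_i\rangle$ form a central series, and the quotient by $\langle b_1,\dots,b_{j-2}\rangle$ is abelian.

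The $p$-group $G_{n-2,p}$ has step $n-2$, and it has no proper subgroup of index less than $p$. Given $C$, apply Theorem \ref{thm:construction} with $p>C$. The only subgroup of $\pi_1(M)$ of index at most $C$ is $\pi_1(M)$ itself. Its step is $n-2$, so each of its nilpotent bases has length at least $n-1$. This proves (1).

For (2), Theorem \ref{thm:construction} realizes $G_{n-2,p}$ in dimension $n$. Suppose that it is the fundamental group of a closed $d$-manifold with $\Ric\ge0$, where $2\le d<n$ and $p>C(d)$. Then the whole group has a nilpotent basis of length at most $d-1\le n-2$, which is impossible. \qed

\end{document}
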